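\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\hq}{\hat q}

\title{\bf\textsc{Edge flips in the continuum: a polynomially mixing diffusion on the Brownian sphere}}
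\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a reversible diffusion on the space of Brownian spheres which is the natural continuum counterpart of the edge flip Markov chain on planar maps: the surface keeps its area and is continually sheared by a local random noise. We prove that this diffusion is ergodic and that its correlations decay polynomially. On a sphere of area $A$ it both moves and mixes on the time scale $A^{1/2}$, which corresponds to $n^{3/2}$ flips on a map with $n$ faces. The main ingredient is a Belavin--Polyakov--Zamolodchikov identity for a pair of correlated Gaussian free fields. Convergence of the discrete chain to the diffusion is left as a conjecture.
\end{abstract}

\section{Introduction}

The simplest way to make a random planar map evolve in time is to erase a uniformly chosen edge and redraw it as another diagonal of the resulting face. This is how two-dimensional quantum gravity is usually simulated, and the speed at which such chains forget their past has been studied since Aldous raised the question for triangulations of a polygon \cite{Ald}; see \cite{AFST} for recent progress on that case. On the sphere, Budzinski \cite{Bud} showed that triangulations with $n$ vertices need at least order $n^{5/4}$ flips to mix. Caraceni and Stauffer \cite{CS} placed the relaxation time for quadrangulations with $n$ faces between $n^{5/4}$ and $n^{11/2}$, and Caraceni \cite{Car} obtained a polynomial bound for general maps.

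There is a more basic question behind these exponents. The equilibrium of the chain has a scaling limit, the Brownian sphere \cite{LG,Mie}. Does the \emph{dynamics} make sense in the continuum? If so, what is its time scale, and does the whole surface mix on that scale, or are there quantities that change more slowly?

The Brownian sphere is equivalent to the Liouville quantum gravity sphere with parameter $\gamma=\sqrt{8/3}$ \cite{MS}, and some dynamics on Liouville quantum gravity are known, notably the dynamical Liouville equation of Garban \cite{Gar} and the stochastic Ricci flow of Dub\'edat and Shen \cite{DS}. These add and remove area within a fixed conformal structure; for the latter, time scales like area. A flip does the opposite: it preserves area and changes the conformal structure. As far as we know, no dynamics of this second kind has been constructed on the Brownian sphere. In this paper we construct one and prove that it mixes.

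Let $\gamma=\sqrt{8/3}$ and $S=\C\setminus\{0,1\}$. Take a Brownian sphere of unit area with three uniform marked points, and embed it conformally so that they go to $0,1,\infty$. The surface is then described by its area measure $\mu=e^{\gamma\phi}d^2z$, a random probability measure on $S$ whose law we call $\m$. The field $\phi$ is a function of $\mu$, and it defines a second measure $V=e^{-\gamma\phi/2}d^2z$; precise definitions are in Section~\ref{sec:flips}. An infinitesimal shear of the conformal structure at a point $z$ displaces the other points along the vector field
$$v_z(w)=\frac{w(w-1)}{z(z-1)(z-w)},$$
which has a pole at $z$ and fixes the marked points. Let $\cC$ be the set of functions $F(\mu)=\Psi(\mu(g_1),\dots,\mu(g_k))$, with $\Psi$ smooth and real and $g_i\in C_c^\infty(S;\mathbb R)$. The response of $F$ to the shear is
$$q_F(z)=\sum_{i=1}^k\Psi_i\big(\mu(g_1),\dots,\mu(g_k)\big)\int v_z(w)\,\partial g_i(w)\,\mu(dw),$$
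where $\Psi_i$ are the partial derivatives of $\Psi$ and $\partial,\db$ are the Wirtinger derivatives. We set
\begin{equation}\label{form}
\cE(F,G)=\int\m(d\mu)\,\operatorname{Re}\int_S q_F(z)\,\overline{q_G(z)}\,V(dz),\qquad \cE(F)=\cE(F,F).
\end{equation}
Section~\ref{sec:heur} explains why this is the continuum version of the Dirichlet form of the flip chain. Our results are as follows.

\begin{theorem}\label{thm:exist}
The form $(\cE,\cC)$ is closable in $L^2(\m)$. Its closure is the Dirichlet form of a conservative Markov process $(\mu_t)_{t\ge0}$ with vaguely continuous paths, reversible with respect to $\m$. If $\mu_0$ has law $\m$ and $V_s$ is the measure associated with $\mu_s$, then for every $g\in C_c^\infty(S;\mathbb R)$ the process
$$\mu_t(g)-\frac14\int_0^t\!\!\int_S\mu_s\big(|v_z|^2\Delta g\big)\,V_s(dz)\,ds$$
is a martingale with quadratic variation $2\int_0^t\int_S|\mu_s(v_z\partial g)|^2\,V_s(dz)\,ds$.
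\end{theorem}

In other words, area is carried without any drift by the velocity field $\int v_z\,W(dz,dt)$, where $W$ is a complex white noise with intensity $V_t(dz)\,dt$. We call $(\mu_t)$ the \emph{flip diffusion}.

\begin{theorem}\label{thm:mix}
There is $\delta>0$ with the following property. For every $G\in\cC$ there is a constant $C_G$ such that the stationary flip diffusion satisfies
$$\big|\operatorname{Cov}\big(G(\mu_0),F(\mu_t)\big)\big|\le C_G\,\|F\|_\infty\,t^{-\delta}$$
for all $t\ge1$ and all bounded measurable $F$. Consequently the flip diffusion is ergodic, and the law of $\mu_t$ converges to $\m$ in total variation from every initial law that is absolutely continuous with respect to $\m$.
\end{theorem}

On a sphere of area $A$ the measure $V$ is multiplied by $A^{-1/2}$, so the normalised area measure evolves as $\mu_{t/\sqrt A}$. Since $\E(F(\mu_t)-F(\mu_0))^2\le2t\,\cE(F)$, nothing changes at times $t\ll\sqrt A$. By Theorem~\ref{thm:mix}, everything has been forgotten at times $t\gg\sqrt A$. In the flip chain one unit of time is worth order $n$ steps, so the continuum theory points to $n^{3/2}$ as the relaxation time.

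We should be clear about what we do not prove. We do not show that the discrete chain converges to the flip diffusion, so we obtain no new bound for the discrete chain. Nor do we prove that the flip diffusion has a spectral gap. What we prove in its place is a Poincar\'e inequality with a loss of two Gaussian derivatives (Proposition~\ref{prop:poincare}).

Neither theorem follows from the usual tools. The Cameron--Martin theorem does not apply, since even a smooth shear makes the law of a free field singular. Moreover $V$ is singular with respect to both $\mu$ and Lebesgue measure, so \eqref{form} might well fail to be closable, or have nonconstant functions of zero energy. Two coincidences, both special to $\gamma=\sqrt{8/3}$, come to our help. First, the field that describes the intensity of the noise is the degenerate field $e^{-\gamma\phi/2}$ of Belavin, Polyakov and Zamolodchikov (BPZ) \cite{BPZ}, whose differential equation provides an integration by parts formula. Second, the three marked points and this field form a neutral configuration, so that $\cE$ is an expectation for a \emph{free} field and can be expanded in Wiener chaoses. A BPZ identity for two correlated copies of the field then links each chaos to the previous one, and an induction along the chaoses gives the Poincar\'e inequality.

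The BPZ equation was proved for Liouville theory by Kupiainen, Rhodes and Vargas \cite{KRV}, and Proposition~\ref{prop:ward} below is a two-field variant of it. The special role of the degenerate field in two-dimensional gravity is familiar to physicists (see \cite{Wit}). The idea of building a dynamics from a Dirichlet form on cylinder functions of the area measure is taken from \cite{DS}. Transport by rough Brownian vector fields in a fixed environment is the subject of \cite{LJR}, and diffusions of conformal weldings and curves are studied in \cite{AMT,Cai}.

Section~\ref{sec:flips} contains definitions and the link with edge flips. Section~\ref{sec:torus} rewrites $\cE$ on a flat torus and collects the estimates we need. Section~\ref{sec:ward} proves the identity for correlated fields. Theorem~\ref{thm:exist} is proved in Section~\ref{sec:construct} and Theorem~\ref{thm:mix} in Section~\ref{sec:mix}.

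\section{Edge flips on the Brownian sphere}\label{sec:flips}

\subsection{The free field and its chaos measures}

Write $|w|_+=\max(|w|,1)$, $\omega(z)=z(z-1)$, and $|\nu|$ for the total mass of a measure $\nu$. Let $X$ be the whole-plane Gaussian free field with covariance
$$K(w,w')=-\log|w-w'|+\log|w|_++\log|w'|_+ .$$
Let $X_\kappa$ be its convolution with a smooth radial probability density supported in the disc of radius $\kappa$. We use two Gaussian multiplicative chaos measures,
$$M(dw)=|w|_+^{8/3}\lim_{\kappa\to0}e^{\gamma X_\kappa(w)-\frac{\gamma^2}2\E X_\kappa(w)^2}d^2w,\qquad
U(dz)=\lim_{\kappa\to0}e^{-\frac\gamma2X_\kappa(z)-\frac{\gamma^2}8\E X_\kappa(z)^2}d^2z.$$
The factor $|w|_+^{8/3}$ makes $M$ the limit of $c_\kappa e^{\gamma X_\kappa}d^2w$ for suitable constants $c_\kappa$. The following facts are standard; see \cite{BP,RV} for (F1)--(F3) and \cite{Jan} for (F4).

\begin{itemize}
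\item[(F1)] The measures $M$ and $U$ have no atoms, and the mass they give to a ball has finite negative moments of all orders. For $0<a<3/2$ and balls $B$ of radius $s$ inside a fixed bounded set,
$$\E M(B)^a\le Cs^{\xi(a)},\qquad \xi(a)=\tfrac{10}3a-\tfrac43a^2.$$
\item[(F2)] For measurable $\Phi\ge0$ we have $\E\int\Phi(z,X)\,U(dz)=\int\E\,\Phi\big(z,X-\frac\gamma2K(z,\cdot)\big)\,d^2z$.
\item[(F3)] If $\psi$ is a M\"obius map, then $X\circ\psi$ is a copy of $X$ up to an additive constant. The pullback of $M$ by $\psi$ is, up to a constant factor, $|\psi'|^{10/3}$ times the measure $M$ built from this copy. For $\psi(w)=1/w$ no constants appear.
\item[(F4)] Let $\Pi_r$ be the projection onto the $r$-th Wiener chaos $\cH_r$ of $X$. It is bounded from $L^p$ to $L^2$ for every $p>1$. Call two copies $X^1,X^2$ of $X$ \emph{$\lambda$-correlated} if they are jointly Gaussian with cross-covariance $\lambda K$. If $1<p\le2$, $0\le\lambda\le p-1$ and $A,B\in L^p$, then
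$$\E|A(X^1)B(X^2)|\le\|A\|_p\|B\|_p,\qquad \E[A(X^1)B(X^2)]=\sum_{r\ge0}\lambda^r\,\E[\Pi_rA\cdot\Pi_rB].$$
\end{itemize}

Summing (F1) over dyadic annuli gives two estimates, valid for $s\le1$ and $w$ in a bounded set. For $\beta<2$, small $\eta>0$ and $p>1$ close enough to $1$,
\begin{equation}\label{local}
\Big\|\int_{|w'-w|<s}|w'-w|^{-\beta}M(dw')\Big\|_p\le Cs^{2-\beta-\eta}.
\end{equation}
For $0<a<1/2$, the exponent $\xi(a)-\frac83a$ is positive and
\begin{equation}\label{fractional}
\E\Big(\int_{|w'-w|<s}|w'-w|^{-8/3}M(dw')\Big)^a\le Cs^{\xi(a)-\frac83a}.
\end{equation}

\subsection{The law of the surface}

Set $M_*(dw)=|\omega(w)|^{-8/3}|w|_+^{4/3}M(dw)$. By \eqref{fractional} and (F3) this is a finite measure.

\begin{df}
The law $\m$ is given by
$$\m(F)=\frac1Z\,\E\Big[|M_*|^{-1/2}F\big(M_*/|M_*|\big)\Big],\qquad Z=\E|M_*|^{-1/2}.$$
\end{df}

This is the unit-area Liouville measure with three $\gamma$-insertions of \cite{DKRV}. By \cite{AHS} and \cite{MS} it describes the Brownian sphere with three uniform marked points. The measure $\mu=M_*/|M_*|$ is the chaos of the field
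$$\phi=X-\gamma\log|\omega|+\tfrac\gamma2\log|\cdot|_+-\tfrac1\gamma\log|M_*|.$$
The chaos of $-\gamma\phi/2$ is, up to a deterministic constant,
$$V(dz)=|M_*|^{1/2}\,|\omega(z)|^{4/3}\,U(dz),$$
and we take this as the definition of $V$. It is a function of $\mu$, because $\phi$ is \cite{BSS}.

For $z\in S$, define
$$\rho_z(w)=|z-w|^{4/3}\,|\omega(w)|^{-8/3},\qquad M_z=\rho_zM,\qquad \mu_z=M_z/|M_z|.$$
(The subscript $z$ will never be confused with a time.) By (F3), the family $(\mu_z)_{z\in S}$ is covariant in law under the M\"obius maps that permute $0,1,\infty$.

\begin{lemma}\label{lem:campbell}
For measurable $\Phi\ge0$,
$$\int\m(d\mu)\int_S\Phi(z,\mu)\,V(dz)=\frac1Z\int_S\E\,\Phi(z,\mu_z)\,|\omega(z)|^{4/3}\,d^2z.$$
\end{lemma}

\begin{proof}
The factors $|M_*|^{-1/2}$ and $|M_*|^{1/2}$ cancel, and we can apply (F2). Shifting $X$ by $-\frac\gamma2K(z,\cdot)$ multiplies $M_*$ by $e^{-\frac43K(z,\cdot)}$, which turns it into $|z|_+^{-4/3}M_z$.
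\end{proof}

The cancellation in this proof is the neutrality mentioned in the introduction. Note a consequence of the lemma: a set of measures is $\m$-negligible if and only if, for almost every $z$, it is negligible for the law of $\mu_z$.

\subsection{Why this is the flip dynamics}\label{sec:heur}

This subsection is heuristic and is not used in any proof. Embed a large random map conformally, flip each edge at rate one, and suppose that the faces around an edge $e$ sit at $z_e$ and have diameter $\eps_e$. Flipping $e$ is a shear of order one, in a random direction, on a region of area $\eps_e^2$. It changes $F$ by about $\eps_e^2\operatorname{Re}(e^{i\theta}q_F(z_e))$. The Dirichlet form of the chain should therefore be proportional to the mean of $\sum_e\eps_e^4|q_F(z_e)|^2$.

The measure $\sum_e\eps_e^4\delta_{z_e}$ is a local function of the surface, and under a change of coordinates it scales like the fourth power of length. It should thus be proportional to $e^{\alpha\phi}d^2z$, where the conformal weight $\frac\alpha2(Q-\frac\alpha2)$ equals $-1$, with $Q=\frac2\gamma+\frac\gamma2$. The admissible root is $\alpha=Q-\sqrt{Q^2+4}$, and it equals $-\gamma/2$ precisely when $\gamma^2=8/3$. Since $n$ plays the role of area, the constant of proportionality is of order $n^{\alpha/\gamma}=n^{-1/2}$.

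We conjecture accordingly that, for the stationary flip chain on quadrangulations or triangulations of size $n$ with three marked vertices, the embedded area measure after $\lfloor tn^{3/2}\rfloor$ steps converges as a process to $\mu_{ct}$, for some $c>0$.

\section{The Dirichlet form on a flat torus}\label{sec:torus}

For $F\in\cC$ we consider the random functions
$$h(z)=F(\mu_z),\qquad q(z)=q_F(z)\ \text{evaluated at }\mu=\mu_z.$$
Their derivatives in $z$ are controlled by the variables $J_b(z)=\int|z-w|^{-b}\mu_z(dw)$. By Jensen's inequality, $J_bJ_{b'}\le J_{b+b'}$.

\begin{lemma}\label{lem:J}
For every $\eta>0$ there is $p>1$ such that, for all $R>0$ and $b\in\{1,2,3\}$,
$$\|J_b(z)\|_p\le C_R\,|\omega(z)|^{\frac23-b-\eta}\qquad(z\in S,\ |z|\le R).$$
\end{lemma}

\begin{proof}
By the symmetry $z\mapsto1-z$ we may assume $\operatorname{Re}z\le1/2$. We may also assume $R\ge1$. Put $s=\min(|z|,1)/4$, which is comparable to $|\omega(z)|$. We have $|M_z|\ge c\,Y$, where $Y$ is the $M$-mass of the unit disc centred at $R+3$, and $1/Y$ has all moments. We split the domain of integration into three parts.

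On $\{|w-1|<1/4\}\cup\{|w|>R+1\}$ the integrand is bounded.

The disc $B=\{|w|<s\}$ contributes at most $Cs^{-b}\mu_z(B)$. For $a<1/2$,
$$\mu_z(B)^p\le\mu_z(B)^a\le C\Big(\frac{s^{4/3}}Y\int_{|w|<1}|w|^{-8/3}M(dw)\Big)^a.$$
By \eqref{fractional} and H\"older's inequality, the contribution has $L^p$ norm at most $Cs^{-b+4a/(3p)}$. This is enough when $a$ is close to $1/2$ and $p$ is close to $1$.

The remaining region contributes at most $CY^{-1}\int|z-w|^{4/3-b}|w|^{-8/3}M(dw)$. Take $p'>p$ close to $1$. By \eqref{local}, the part of this integral over $\{|w-z|<s\}$ has $L^{p'}$ norm at most $Cs^{-8/3}s^{10/3-b-\eta}$. On the rest, $|z-w|$ is comparable to $|w|$. By (F1), the annulus $\{\ell\le|w|<2\ell\}$ contributes at most $C\ell^{2/3-b-\eta}$ in $L^{p'}$, and the sum over dyadic $\ell\ge s$ is at most $Cs^{2/3-b-\eta}$. H\"older's inequality removes the factor $Y^{-1}$.
\end{proof}

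We need a class of functions which contains $\db h$ and $\bar q$.

\begin{df}
An \emph{observable} is a finite sum of the form
$$Y(z,\mu)=F_0(\mu)+\sum_jc_j(z)\,F_j(\mu)\int\frac{g_j(w)}{\bar z-\bar w}\,\mu(dw),$$
where $F_j\in\cC$, each $c_j$ is antiholomorphic on $S$, and each $g_j$ is either the constant $1$ or an element of $C_c^\infty(S;\C)$. We identify $Y$ with the random function $z\mapsto Y(z,\mu_z)$. The \emph{shear derivative} $\cT Y$ is defined by the chain and product rules from
$$\cT\mu(g)=\mu(v_z\,\partial g),\qquad \cT\int\frac{g(w)}{\bar z-\bar w}\,\mu(dw)=\int\frac{v_z(w)\,\partial g(w)}{\bar z-\bar w}\,\mu(dw),\qquad \cT c_j=0.$$
\end{df}

Derivatives in $z$ will be computed under the integral sign, away from $w=z$. Thus
\begin{equation}\label{drho}
\partial_z\rho_z=\frac23\,\frac{\rho_z}{z-w},\qquad \partial_z^2\rho_z=-\frac29\,\frac{\rho_z}{(z-w)^2},
\end{equation}
and for instance $\db\mu_z(g)=\frac23\int\frac{g(w)-\mu_z(g)}{\bar z-\bar w}\mu_z(dw)$. In particular $\db h$ is an observable. Since $v_z(w)$ is holomorphic in $z$, comparing the two sides term by term gives
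\begin{equation}\label{commute}
\cT h=q,\qquad \cT(\db h)=\db q.
\end{equation}

Let us justify this way of differentiating. Define the \emph{order} of an expression as the number of derivatives taken, plus the number of factors $(z-w)^{-1}$ or $(\bar z-\bar w)^{-1}$ in each of its terms before differentiation. We shall never exceed order $3$. Replace $|z-w|^2$ by $|z-w|^2+\eps^2$ in the numerator of $\rho_z$, and in the denominators of $\frac1{z-w}=\frac{\bar z-\bar w}{|z-w|^2}$ and of its conjugate. The resulting expressions are smooth in $z$. By Jensen's inequality, those of order at most $3$ are bounded, locally uniformly in $z$, by a constant times
$$1+\frac{\int(|z-w|^2+\eps^2)^{-5/6}|\omega(w)|^{-8/3}M(dw)}{|M_z|}\le1+J_3(z).$$
By dominated convergence they tend in $L^p$ to the formal derivatives, which are therefore weak derivatives, locally bounded in $L^p$.

Now let $\T$ be the compact Riemann surface of the equation $y^3=z(z-1)$. It is a triple cover of the sphere, branched over $0,1,\infty$. The holomorphic form $du=dz/y^2$ has no zeros, so $\T$ is a flat torus with local coordinate $u$. We regard $h$ and $q$ as functions on $\T$ and put
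$$D=\partial_u=y^2\partial_z,\qquad \hq=y^4q,\qquad \cD=\partial_z^2+\frac23\,\frac{\omega'(z)}{\omega(z)}\,\partial_z.$$
Then $D^2=y^4\cD$. By Lemma~\ref{lem:campbell},
\begin{equation}\label{formtorus}
\cE(F)=\frac1{3Z}\int_\T\E|\hq|^2\,d^2u.
\end{equation}
Let $d(u)$ be the distance from $u$ to the set of branch points.

\begin{lemma}\label{lem:torus}
For $F\in\cC$ and $\eta>0$ there are $p>1$ and $C$ such that, away from the branch points,
$$\|\nabla_u^jh\|_p\le Cd^{\,2-j-\eta}\quad(j=1,2,3),\qquad\|\hq\|_2\le Cd,\qquad\|\nabla_u\hq\|_p\le C.$$
In particular $\cE(F)<\infty$.
\end{lemma}

\begin{proof}
On compact sets the bounds follow from Lemma~\ref{lem:J}, since $|q|^2\le CJ_1^2\le CJ_2$. The M\"obius maps that permute $0,1,\infty$ preserve $\cC$ and $|du|$, and $q\,dz^2$ transforms as a quadratic differential. It is therefore enough to work near $z=0$, where $|z|$ is comparable to $d^3$.

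A derivative of $h$ of order $i$ in $z,\bar z$ is bounded by $CJ_i$. A derivative of order $j$ in $u,\bar u$ is thus bounded by $C\sum_{i=1}^jd^{\,3i-j}J_i$, and Lemma~\ref{lem:J} gives the first estimate. Next,
$$\hq=y\sum_i\Psi_i\int\frac{\omega(w)\,\partial g_i(w)}{z-w}\,\mu_z(dw).$$
Here $y$ is a local coordinate vanishing at the branch point, and $z$ stays away from the supports of the $g_i$. Hence $|\hq|\le Cd$ and $|\nabla_u\hq|\le C(1+d^3J_1)$.
\end{proof}

\section{A BPZ identity for two correlated fields}\label{sec:ward}

\begin{proposition}\label{prop:ward}
There is $\lambda_0>0$ such that the following holds for all $\lambda\in[0,\lambda_0]$ and $z\in S$. Let $X^1,X^2$ be $\lambda$-correlated, and let $Y,Y'$ be observables, evaluated on $X^1$ and $X^2$ respectively. Then
\begin{equation}\label{ward2}
\E\big[(\cT Y)Y'+Y(\cT Y')\big]=\frac32\,\E\big[(\cD Y)Y'+Y(\cD Y')+2\lambda\,\partial Y\,\partial Y'\big].
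\end{equation}
In particular, taking $Y'=1$,
\begin{equation}\label{ward1}
\E[\cT Y]=\tfrac32\,\cD\,\E[Y].
\end{equation}
\end{proposition}

\begin{proof}
Fix $z$ and write $x=z-w$, $\rho=\rho_z$, $v=v_z$. Let $M^1,M^2$ be the chaos measures of the two fields. We can write $YY'=\Phi((t_i)_{i\in I})$, with
$$t_i=M^{a(i)}(\rho g_i),\qquad a(i)\in\{1,2\}.$$
Each $g_i$ is $1$, a test function, or one of these divided by $\bar x$, and $\Phi$ is homogeneous of degree zero in the variables of each field separately. Put $\lambda_{ij}=1$ if $a(i)=a(j)$ and $\lambda_{ij}=\lambda$ otherwise. Euler's relations give
\begin{equation}\label{euler}
\sum_i\Phi_it_i=0,\qquad \Phi_i+\sum_j\lambda_{ij}\Phi_{ij}t_j=0,\qquad\sum_{i,j}\lambda_{ij}\Phi_{ij}t_it_j=0.
\end{equation}
With $f_i=\rho g_i$, we shall prove that
\begin{multline}\label{ibp}
\E\sum_i\Phi_i\,M^{a(i)}\big(\partial_w(vf_i)\big)\\
=\frac23\,\E\sum_{i,j}\lambda_{ij}\Phi_{ij}\iint\frac{v(w)-v(w')}{w-w'}\,f_i(w)f_j(w')\,M^{a(i)}(dw)M^{a(j)}(dw'),
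\end{multline}
where $\partial_w$ is taken away from $0,1,z$.

\smallskip\noindent\emph{Step 1: smooth data.} For $\eps\in(0,1)$ put $\langle x\rangle=(|x|^2+\eps^2)^{1/2}$. Replace $1/\bar x$ by $x/\langle x\rangle^2$ in the $g_i$, and replace $v$ and $\rho$ by
$$v^\eps=\frac{\omega(w)}{\omega(z)}\,\frac{\bar x}{\langle x\rangle^2},\qquad
\rho^\eps=\frac{\langle x\rangle^{4/3}}{(|w|^2+\eps^2)^{4/3}(|w-1|^2+\eps^2)^{4/3}(1+\eps^2|w|^2)^{10}}.$$
With constants that depend on $z$ but not on $\eps$, we have
\begin{equation}\label{vbounds}
\begin{gathered}
|\nabla v^\eps|+|v^\eps\,\partial_w\log\rho^\eps|\le C\big(1+\langle x\rangle^{-2}\big),\\
\Big|\frac{v^\eps(w)-v^\eps(w')}{w-w'}\Big|\le C\big(1+\langle x\rangle^{-1}\big)\big(1+\langle x'\rangle^{-1}\big),
\end{gathered}
\end{equation}
where $x'=z-w'$. The first bound uses the fact that $v^\eps$ vanishes at $0$ and $1$ and grows linearly. The second follows from the first if $|w-w'|\le\frac12\max(\langle x\rangle,\langle x'\rangle)$, and otherwise from $|v^\eps|\le C(\langle x\rangle^{-1}+\langle x\rangle)$.

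We prove \eqref{ibp} for these data; in this step $v$ and $f_i$ denote the regularised functions. Replace $M^a$ by $M^a_\kappa=c_\kappa e^{\gamma X^a_\kappa}d^2w$. Integration by parts in $w$ gives
$$M^a_\kappa\big(\partial_w(vf_i)\big)=-\gamma\,M^a_\kappa\big(vf_i\,\partial X^a_\kappa\big).$$
The covariance of $X_\kappa$ has the form $L_\kappa(w-w')+\ell_\kappa(w)+\ell_\kappa(w')$. Here $\partial L_\kappa(\zeta)$ is odd, bounded in modulus by $1/(2|\zeta|)$, and equal to $-1/(2\zeta)$ for $|\zeta|>2\kappa$.

We now apply Gaussian integration by parts to the factor $\partial X^a_\kappa(w)$. All terms are integrable, because $\rho^\eps$ decays fast and $M^a_\kappa(\rho^\eps)$ has all negative moments. The terms that contain $\partial\ell_\kappa(w)$ cancel by the second relation in \eqref{euler}, and $\partial L_\kappa(0)=0$. After symmetrising in $(i,w)$ and $(j,w')$, the left side of \eqref{ibp} becomes
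$$-\frac{\gamma^2}2\,\E\sum_{i,j}\lambda_{ij}\Phi_{ij}\iint\big(v(w)-v(w')\big)\,\partial L_\kappa(w-w')\,f_i(w)f_j(w')\,M_\kappa^{a(i)}(dw)M_\kappa^{a(j)}(dw').$$
By homogeneity and \eqref{vbounds}, both sides are built from averages of uniformly bounded functions against the probability measures $\rho^\eps M^a_\kappa/M^a_\kappa(\rho^\eps)$. As $\kappa\to0$ these measures converge weakly in probability, and their limits have no atoms. Since $\gamma^2/4=2/3$, bounded convergence yields \eqref{ibp} for the regularised data.

\smallskip\noindent\emph{Step 2: removing $\eps$.} Let $\nu^a=\rho^\eps M^a/M^a(\rho^\eps)$. By \eqref{vbounds}, each term of the regularised identity is bounded by a product of $\nu^a$-averages of powers of $1+\langle x\rangle^{-1}$, of total degree at most $3$ for each field. By Jensen's inequality it is at most $C\,J^*(X^1)J^*(X^2)$, where
$$J^*=1+\frac1{M(B')}\int_B|x|^{-5/3}M(dw).$$
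Here $B$ is a small disc around $z$, and $B'$ is a fixed disc whose closure avoids $0,1,z$. By \eqref{local}, $J^*\in L^p$ for some universal $p>1$. By (F4), the product is integrable if $\lambda\le\lambda_0:=p-1$. All the integrals converge almost surely as $\eps\to0$, by dominated convergence, and \eqref{ibp} follows.

\smallskip\noindent\emph{Step 3: the algebra.} We have $v(w)=\frac1x-\frac{z+w-1}{\omega(z)}$. Hence
$$\frac{v(w)-v(w')}{w-w'}=\frac1{xx'}-\frac1{\omega(z)}.$$
Using $\partial_w\log\rho=-\frac2{3x}-\frac43\frac{\omega'(w)}{\omega(w)}$ and \eqref{drho}, we also find
$$\partial_w(v\rho)=\rho\Big(\frac1{3x^2}-\frac23\,\frac{\omega'(z)}{\omega(z)}\,\frac1x+\frac1{\omega(z)}\Big)=-\frac32\,\cD\rho+\frac\rho{\omega(z)}.$$
Substitute these two formulas in \eqref{ibp}. The terms in $1/\omega(z)$ vanish by \eqref{euler}, and $\rho/x=\frac32\partial_z\rho$. We obtain
\begin{multline*}
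\E\sum_i\Phi_i\,M^{a(i)}(\rho v\,\partial_wg_i)\\
=\frac32\,\E\Big[\sum_i\Phi_i\,M^{a(i)}(g_i\cD\rho)+\sum_{i,j}\lambda_{ij}\Phi_{ij}\,M^{a(i)}(g_i\partial_z\rho)\,M^{a(j)}(g_j\partial_z\rho)\Big].
\end{multline*}
The functions $g_i$ and the coefficients $c_j$ are annihilated by $\partial_z$. By the chain rule, the last display is therefore \eqref{ward2}.
\end{proof}

\section{Construction of the flip diffusion}\label{sec:construct}

Let $\mathbf M(dz,d\mu)=\m(d\mu)V(dz)$, so that $\cE(F)$ is the squared norm of $q_F$ in $L^2(\mathbf M)$. For smooth $\theta$ we have the chain rule $q_{\theta(F)}=\theta'(F)q_F$.

\begin{lemma}\label{lem:closable}
If $F_n\in\cC$ tend to $0$ in $L^2(\m)$ and $q_{F_n}$ tend to $q_\infty$ in $L^2(\mathbf M)$, then $q_\infty=0$.
\end{lemma}

\begin{proof}
On $S'\times\{\text{measures}\}$, with $S'\subset S$ compact, $\mathbf M$ is finite and $F_n\to0$ in measure. Replace $F_n$ by $\theta(F_n)$, where $\theta$ is smooth, compactly supported and equal to the identity near $0$. This does not change the limit $q_\infty$, so we may assume that the $F_n$ are uniformly bounded.

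Let $G\in\cC$ and $\chi\in C_c^\infty(S)$, and let $\cD^t$ be the formal transpose of $\cD$. Applying \eqref{ward1} to $F_nG$ gives
$$\int\chi\,\E[q_{F_n}G]\,d^2z=\int\E\Big[F_n\Big(\tfrac32(\cD^t\chi)\,G-\chi\,q_G\Big)\Big]d^2z,$$
where everything is evaluated at $\mu_z$. The right side tends to $0$ by dominated convergence. By Lemma~\ref{lem:campbell}, $q_\infty$ is orthogonal in $L^2(\mathbf M)$ to all products of a test function of $z$ and an element of $\cC$. These products span a dense subspace.
\end{proof}

\begin{lemma}\label{lem:generator}
For $F=\Psi(\mu(g_1),\dots,\mu(g_k))$, define
$$\cL F=\int_S\Big(\sum_{i,j}\Psi_{ij}\,\mu(v_z\partial g_i)\,\overline{\mu(v_z\partial g_j)}+\frac14\sum_i\Psi_i\,\mu\big(|v_z|^2\Delta g_i\big)\Big)V(dz).$$
Then $\cL F\in L^1(\m)$, and $\cE(F,G)=-\m(G\,\cL F)$ for all $G\in\cC$.
\end{lemma}

\begin{proof}
The integrand is $\cT\overline{q_F}$. Evaluated at $\mu_z$ and multiplied by $|y|^8$, it is bounded by $CJ_2$ on compact sets and by a constant near the branch points. This proves integrability. Now apply \eqref{ward1} to the observable $G\,\overline{q_F}$ and multiply by $|y|^8$. Writing $\hq_F=y^4q_F$ and $\hq_G=y^4q_G$, we get
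$$\E\big[\hq_G\,\overline{\hq_F}\big]+|y|^8\,\E\big[G\,\cT\overline{q_F}\big]=\tfrac32\,D^2\,\E\big[G\,\overline{\hq_F}\big].$$
By Lemma~\ref{lem:torus}, the gradient of $\E[G\,\overline{\hq_F}]$ is bounded. The integral of the right side over $\T$, with discs of radius $s$ around the branch points removed, is therefore $O(s)$. We let $s\to0$ and use Lemma~\ref{lem:campbell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Lemma~\ref{lem:closable} shows that $\cE$ is well defined on $\m$-equivalence classes and closable. The sub-probability measures on $S$ form a compact metrisable space for the vague topology; let $\mathcal X$ be the support of $\m$ in this space. By the Stone--Weierstrass theorem, $\cC$ is dense in $C(\mathcal X)$. It contains the constants, which have zero energy, and by the chain rule the form is Markovian.

The form is also strongly local. Indeed, apply Lemma~\ref{lem:closable} to $F_n=\theta(n(F-c))/n$, with $\theta$ as in its proof. This shows that $q_F=0$ almost everywhere on $\{F=c\}$, so $\cE(F,G)=0$ whenever $G$ is constant on the support of $F$.

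The closure of $\cE$ is thus a regular, strongly local and conservative Dirichlet form on $L^2(\mathcal X,\m)$. It is associated with an $\m$-symmetric diffusion by \cite[Sections 3.1 and 7.2]{FOT}. Let $P_t$ be its semigroup.

Every bounded element of the domain is a limit in the form norm of uniformly bounded elements of $\cC$. The identity of Lemma~\ref{lem:generator} therefore extends to $G=P_sH$, for bounded $H$ and $s>0$. This gives $\frac d{ds}\m(F\,P_sH)=\m(\cL F\,P_sH)$, that is, $P_tF-F=\int_0^tP_s\cL F\,ds$ in $L^1(\m)$. By the Markov property, $F(\mu_t)-\int_0^t\cL F(\mu_s)\,ds$ is a martingale for the stationary process. The last statement of the theorem follows by taking $F=\mu(g)$ and $F=\mu(g)^2$.
\end{proof}

\section{Mixing of the flip diffusion}\label{sec:mix}

Throughout this section $\|\cdot\|$ is the $L^2$ norm with respect to the law of $X$, and $\langle A,B\rangle=\E[AB]$ is the \emph{bilinear} pairing. For $F\in\cC$ we write $h_r=\Pi_rh$ and $\hq_r=\Pi_r\hq$. By (F4), the bounds of Lemma~\ref{lem:torus} hold for $h_r$ and $\hq_r$ in the norm $\|\cdot\|$, with constants that depend on $r$. In particular $h_r$ and its gradient are bounded and its second derivatives are square integrable, so $h_r$ belongs to the Sobolev space $H^2(\T;\cH_r)$. We put
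$$e_r=\int_\T\|D\bar Dh_r\|^2\,d^2u=\int_\T\|\bar D^2h_r\|^2\,d^2u,\qquad e_{-1}=0,\qquad b_r=\Big(\int_\T\|\hq_r\|^2\,d^2u\Big)^{1/2}.$$
The two expressions for $e_r$ agree by Parseval's identity. By \eqref{formtorus}, $\sum_rb_r^2=3Z\,\cE(F)$. We first bound the $e_r$ in terms of the $b_r$, and then bound $h_r$ in terms of the $e_r$.

\subsection{From one chaos to the next}

\begin{lemma}\label{lem:recursion}
For all $r\ge0$,
\begin{equation}\label{bochner}
\int_\T\langle\hq_r,\bar D^2h_r\rangle\,d^2u=\frac32\,(e_r-e_{r-1}).
\end{equation}
Consequently $\sum_{r\ge0}(r+1)^{-2}e_r\le\frac{16}3Z\,\cE(F)$.
\end{lemma}

\begin{proof}
Apply \eqref{ward2} with $Y=Y'=\db h$, and use \eqref{commute} and the symmetry between the two fields. By (F4), both sides are power series in $\lambda$ near $0$. Comparing the coefficients of $\lambda^r$ and multiplying by $|y|^8$, we find
$$\langle\bar D\hq_r,\bar Dh_r\rangle=\frac32\Big(\langle D^2\bar Dh_r,\bar Dh_r\rangle+\langle D\bar Dh_{r-1},D\bar Dh_{r-1}\rangle\Big),$$
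with the convention $h_{-1}=0$.

We integrate this over $\T$ with discs of radius $s$ around the branch points removed. We integrate by parts in $\bar D$ on the left, and in $D$ in the first term on the right. By Lemma~\ref{lem:torus}, the boundary terms are $O(s^{3-\eta})$ and $O(s^{2-2\eta})$ respectively. Since $D\bar Dh_r$ is real, letting $s\to0$ gives
$$-\int_\T\langle\hq_r,\bar D^2h_r\rangle\,d^2u=\frac32\,(-e_r+e_{r-1}),$$
which is \eqref{bochner}.

The Cauchy--Schwarz inequality now yields $e_r-e_{r-1}\le\frac23b_r\sqrt{e_r}$, and so $\sqrt{e_r}\le\sqrt{e_{r-1}}+\frac23b_r$. Hence $\sqrt{e_r}\le\frac23\sum_{j\le r}b_j$. By Hardy's inequality for sequences,
$$\sum_r\frac{e_r}{(r+1)^2}\le\frac49\cdot4\sum_rb_r^2=\frac{16}3Z\,\cE(F).\qedhere$$
\end{proof}

\subsection{A Poincar\'e inequality}

The numbers $e_r$ only measure how $h$ depends on $z$. But moving $z$ amounts to shifting the field, so they also detect how $h$ depends on $X$.

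\begin{lemma}\label{lem:trace}
There is a universal constant $C$ such that $\|h_r(z)\|^2\le C(e_r+e_{r-1})$ for all $r\ge1$ and $z\in S$.
\end{lemma}

\begin{proof}
The Cameron--Martin space of $X$ consists of functions modulo constants, with squared norm $\frac1{2\pi}\int|\nabla f|^2$. For $Y\in\cH_r$, let $a_wY\in\cH_{r-1}$ be the $\partial_w$-derivative of its Malliavin gradient, defined for almost every $w$. The derivative of $Y$ in a Cameron--Martin direction $f$, extended complex-linearly in $f$, and the norm of $Y$ are given by
\begin{equation}\label{malliavin}
\partial_fY=\frac2\pi\int a_wY\;\db f(w)\,d^2w,\qquad r\|Y\|^2=\frac2\pi\int\|a_wY\|^2\,d^2w.
\end{equation}

Let $\psi(w')=\sum_i\Psi_i\cdot\big(g_i(w')-\mu_z(g_i)\big)$, with the $\Psi_i$ evaluated at $\mu_z$; this function is bounded by a deterministic constant. Define
$$k(z,w)=\Pi_{r-1}\Big[\frac\gamma2\int\frac{\psi(w')}{w'-w}\,\mu_z(dw')\Big].$$
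By \eqref{local}, the part of the integral over $\{|w'-w|<s\}$ is small in $L^p$, locally uniformly in $(z,w)$. So $k$ is continuous on $S\times S$.

We claim that $a_wh_r(z)=k(z,w)$ for almost every $w$. Given $\chi\in C_c^\infty(S)$, let $f(w')=\frac1\pi\int\frac{\chi(w)}{w'-w}d^2w$. This is a bounded element of the complexified Cameron--Martin space, and $\db f=\chi$. Adding a real bounded function $f_0$ to $X$ multiplies $M$ by $e^{\gamma f_0}$. Hence $\partial_fh=\gamma\int f\psi\,d\mu_z$, and
$$\partial_fh_r=\Pi_{r-1}\partial_fh=\frac2\pi\int\chi(w)\,k(z,w)\,d^2w.$$
Comparison with \eqref{malliavin} proves the claim. On the other hand $\partial h=\frac23\int\frac{\psi(w')}{z-w'}\mu_z(dw')$ by \eqref{drho}, so
\begin{equation}\label{diag}
k(z,z)=-\tfrac{3\gamma}4\,\partial h_{r-1}(z).
\end{equation}

By \eqref{malliavin} and Fubini's theorem, for almost every $w$ the function $u\mapsto k(z(u),w)$ belongs to $H^2(\T;\cH_{r-1})$. Moreover
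$$\int_\C\Lambda(w)\,d^2w=\frac{\pi r}2\,e_r,\qquad\text{where }\Lambda(w)=\int_\T\|D\bar Dk(\cdot,w)\|^2\,d^2u.$$
On a two-dimensional torus, the oscillation of an $H^2$ function is at most a constant times the $L^2$ norm of its Laplacian. This is immediate from Fourier series, and so it also holds for functions with values in a Hilbert space. Since $k$ is continuous, we obtain
$$\|k(z,w)\|^2\le2\|k(w,w)\|^2+C\Lambda(w)$$
for all $z$ and almost all $w$. Integrating in $w$ and using \eqref{malliavin} and \eqref{diag},
$$r\|h_r(z)\|^2\le C\int_\C\|\partial h_{r-1}(w)\|^2\,d^2w+Cre_r.$$
The last integral equals $\frac13\int_\T\|Dh_{r-1}\|^2d^2u$, which is at most $Ce_{r-1}$.
\end{proof}

\begin{proposition}\label{prop:poincare}
There is a universal constant $C$ with the following property. Let $F$ be a bounded function in the domain of the closure of $\cE$, let $h(z)=F(\mu_z)$, and let $c$ be the average of $\E h$ over $\T$. Then
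$$\sum_{r\ge0}\frac1{(r+1)^2}\int_\T\|\Pi_r(h-c)\|^2\,d^2u\le C\,\cE(F).$$
\end{proposition}

\begin{proof}
Suppose first that $F\in\cC$. The integral for $r=0$ is at most $Ce_0$, by Fourier series. The other terms are bounded by Lemma~\ref{lem:trace}, and Lemma~\ref{lem:recursion} concludes.

For general $F$, take $F_n\in\cC$ converging to $F$ in the form norm. Let $\theta$ be smooth and bounded, with $|\theta'|\le1$, and equal to the identity on the range of $F$. Then $\cE(\theta(F_n))\le\cE(F_n)\to\cE(F)$. By the consequence of Lemma~\ref{lem:campbell} noted after its proof, $\theta(F_n(\mu_z))$ converges to $h$ in measure with respect to $(u,X)$. It is uniformly bounded, so it converges in $L^2$, and the inequality passes to the limit.
\end{proof}

\subsection{Noise stability of the area measure}

Proposition~\ref{prop:poincare} is weaker on the high chaoses, so we need to know that little is carried by them. Let $B$ be the disc of centre $-1/2$ and radius $1/4$. For $G\in\cC$ and $z\in B$, put
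$$U_z=\int_B|z-w|^{-2/3}U(dw),\qquad\Gamma_z=\frac{G(\mu_z)}{|M_z|^{1/2}\,U_z}.$$
Insert $1=U(B)/U(B)$ in the definition of $\m$ and apply (F2). The shift turns $M_*$ into $M_z$ and $U(B)$ into $U_z$. For bounded $F$ we get
\begin{equation}\label{represent}
\m(GF)=\frac1Z\int_B\E\big[\Gamma_z\,F(\mu_z)\big]\,d^2z.
\end{equation}
By (F1), all moments of $1/|M_z|$, $1/U_z$ and $\Gamma_z$ are bounded uniformly in $z\in B$.

\begin{lemma}\label{lem:noise}
There is a universal $\delta_0>0$ such that $\sum_{r>n}\|\Pi_r\Gamma_z\|^2\le C_G\,n^{-\delta_0}$ for all $n\ge1$ and $z\in B$.
\end{lemma}

\begin{proof}
Let $X^1,X^2$ be $\lambda$-correlated, with $\tau=1-\lambda$ small. Let $N$ stand for either $M$ or $U$, with parameter $\alpha=\gamma$ or $\alpha=-\gamma/2$. We first show that, if $|f|\le1$ and $f$ vanishes outside the unit disc, then
\begin{equation}\label{noisebasic}
\E|N^1(f)-N^2(f)|\le C\sqrt\tau.
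\end{equation}
Write $X^i=\sqrt\lambda\,W^0+\sqrt\tau\,W^i$ with independent copies $W^0,W^1,W^2$ of $X$. Let $N^0$ be the chaos of $\alpha\sqrt\lambda\,W^0$ on the unit disc. Conditionally on $W^0$, the measure $N^i$ is the chaos of $\alpha\sqrt\tau\,W^i$ with base measure $N^0$. So $N^i(f)$ has conditional mean $N^0(f)$ and conditional variance at most
$$\iint\big||w-w'|^{-\alpha^2\tau}-1\big|\,N^0(dw)N^0(dw')\le C\tau\sum_{j\ge0}(j+1)\,2^{3j\tau}\sum_{Q}N^0(Q)^2,$$
where $Q$ ranges over the dyadic squares of side $2^{-j}$.

Take $p=5/4$. The measure $N^0$ is distributed as a conditional expectation of $M$, so (F1) gives $\E N^0(Q)^p\le C2^{-j\xi(p)}$, where $\xi(p)=2+\frac1{12}$. By subadditivity of $t\mapsto t^{p/2}$, the conditional variance raised to the power $p/2$ has mean at most
$$C\tau^{p/2}\sum_j(j+1)\,2^{j(2\tau-1/12)}\le C\tau^{p/2}.$$
This proves \eqref{noisebasic}.

Now $\Gamma_z$ is a function of $|M_z|$, $U_z$ and the integrals $M_z(g_i)$. Use (F3) to map the exterior of the unit disc to its interior. Each of these variables is then a sum of at most two integrals over the unit disc, against a weight with at most two singularities. These are of order $8/3$ for $M$ and $2/3$ for $U$.

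Cut out discs of radius $s$ around the singularities. By \eqref{fractional} with $a=1/4$ for $M$, and by a first moment for $U$, they contribute at most $s^{c}$ outside an event of probability $Cs^c$, for a universal $c>0$. On the remainder the weights are bounded by $Cs^{-8/3}$, and \eqref{noisebasic} applies. Choose $s=\tau^{1/10}$. We find a universal $c'>0$ such that, outside an event of probability $C\tau^{c'}$, each of our variables changes by at most $C\tau^{c'}$ when $X^1$ is replaced by $X^2$.

The local Lipschitz constant of $\Gamma_z$, as a function of these variables, is polynomial in $1/|M_z|$ and $1/U_z$. The moment bounds stated before the lemma then give a universal $\delta_0>0$ such that
$$2\sum_r(1-\lambda^r)\|\Pi_r\Gamma_z\|^2=\E\big(\Gamma_z(X^1)-\Gamma_z(X^2)\big)^2\le C_G\,\tau^{\delta_0}.$$
It remains to take $\tau=1/n$ for large $n$.
\end{proof}

\subsection{The decay of correlations}

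\begin{proof}[Proof of Theorem~\ref{thm:mix}]
We may assume that $\m(G)=0$ and $\|F\|_\infty\le1$. The function $P_tF$ is bounded by $1$, and by the spectral theorem it lies in the domain of the form, with $\cE(P_tF)\le1/t$. Let $h(z)=(P_tF)(\mu_z)$, and let $c\in[-1,1]$ be the constant of Proposition~\ref{prop:poincare}. By \eqref{represent},
$$\operatorname{Cov}\big(G(\mu_0),F(\mu_t)\big)=\m\big(G\,(P_tF-c)\big)=\frac1Z\int_B\sum_{r\ge0}\big\langle\Pi_r\Gamma_z,\Pi_r(h(z)-c)\big\rangle\,d^2z.$$
By Proposition~\ref{prop:poincare} and the Cauchy--Schwarz inequality, the terms with $r\le n$ contribute at most $C_G\,n\,t^{-1/2}$. By Lemma~\ref{lem:noise} and the bound $|h-c|\le2$, the others contribute at most $C_G\,n^{-\delta_0/2}$. Taking $n=\lceil t^{1/4}\rceil$ proves the estimate, with $\delta=\min(1/4,\delta_0/8)$.

The estimate says that $P_tG\to\m(G)$ in $L^1(\m)$ for every $G\in\cC$. Since $\cC$ is dense in $L^1(\m)$ and $P_t$ is a contraction, the same holds for every $G\in L^1(\m)$. This gives ergodicity and, when $G$ is the density of the initial law, convergence in total variation.
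\end{proof}

\begin{remark}
The only obstacle to a spectral gap in this argument is the weight $(r+1)^{-2}$ in Proposition~\ref{prop:poincare}. It comes from summing the increments in \eqref{bochner}. We expect that the flip diffusion does have a gap, but our method does not show it.
\end{remark}

\end{document}
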